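\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\sM}{\mathcal M}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sN}{\mathcal N}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[Hodge Integrals and Curves with Given $p$-Torsion]{Hodge Integrals and the Number of\\ Curves with Given $p$-Torsion}
\author{Claude}
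\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\sA_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$, and let $\sM_g\subset\overline{\sM}_g$ be the stacks of smooth and of stable curves of genus $g$. We write $\EE$ for the Hodge bundle and $\lambda_i=c_i(\EE)$. To a strict partition $\mu=(g\geq\mu_1>\dots>\mu_a>0)$ we attach the class
$$Q_\mu=\operatorname{Pf}(Q_{\mu_k,\mu_l})_{k<l},\qquad
Q_{i,j}=\lambda_i\lambda_j+2\sum_{k=1}^j(-1)^k\lambda_{i+k}\lambda_{j-k},$$
where a part $0$ is appended if $a$ is odd. The same polynomials give the Schubert classes of the Lagrangian Grassmannian \cite{Pra}.

In characteristic $p$, the isomorphism class of the $p$-torsion divides $\sA_g$ into the Ekedahl--Oort strata $Z_\mu$ \cite{Oo}, which we index as in \cite{EG}. The stratum $Z_\mu$ has codimension $|\mu|$, and its points have $a$-number $a$. For example, $\overline Z_{(d)}$ is the locus of $p$-rank at most $g-d$, and $Z_{(g,\dots,1)}$ is the superspecial locus. For $g=1$ the latter is counted by the Eichler--Deuring formula
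$$\sum_{E\ \text{supersingular}}\frac1{|\operatorname{Aut}E|}=\frac{p-1}{24}=(p-1)\int_{\overline{\sM}_{1,1}}\lambda_1 .$$

For a family $X\to\sA_g$ of dimension $|\mu|$, define
$$n_\mu(X,p)=\#\{\text{isolated points of the preimage of }\overline Z_\mu\text{ in }X\otimes\overline{\mathbb F}_p\}.$$
The problem is to find how this number grows with $p$, above all for $X=\sM_g$. We refer to \cite{Pri} for the open questions on the existence and the number of curves with given $p$-torsion.

For $\sM_2$ and $\sM_3$ one is counting superspecial curves, and the answer follows from class number formulae \cite{IKO,Br}. Cavalieri and Pries \cite{CP} obtained mass formulae, with multiplicities, for one-dimensional families, and proposed an extension to families of higher dimension. The classes of the $\overline Z_\mu$ are known \cite{EG,WZ}, but they do not determine $n_\mu$. One difficulty is that the multiplicities are unknown. Another is that the intersection on $\overline{\sM}_g$ is never proper for $g\geq3$, since chains of supersingular elliptic curves have moduli and lie in every closed stratum. To our knowledge no asymptotic formula was known for any $\sM_g$ with $g\geq4$.

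We prove that for every $g\geq3$ and every $\mu$ with $|\mu|=3g-3$,
\begin{equation}\label{main}
n_\mu(\sM_g,p)\sim p^{N(\mu)}\int_{\overline{\sM}_g}Q_\mu\qquad(p\to\infty).
\end{equation}
The exponent $N(\mu)$ is explicit, the Hodge integral is positive, and almost all the points are transversal. The same holds for every generically finite family over a number field with Zariski dense monodromy.

In Section 2, we cut out the strata in several steps, following the construction of the canonical filtration \cite{Oo,MW}. In Section 3, we bound the excess intersections of subvarieties that are horizontal for the Gauss--Manin connection. This combines the Ax--Schanuel theorem of \cite{BCFN} with Stepanov's method, which was applied to solutions of differential equations modulo $p$ in \cite{HB,GW}. Discarding excess terms of lower order in $p$ is an idea familiar from Hrushovski's twisted Lang--Weil estimate \cite{Hr}. In Section 4, we prove the general formula, and in Section 5 we apply it to curves. Section 6 states a refinement that we have not proved.

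\section{Basic properties of Ekedahl--Oort strata}

Fix $\mu$ with $d=|\mu|\geq1$. Let $H$ be a symplectic space with basis $b_1,\dots,b_{2g}$, where $b_i$ is paired with $b_{2g+1-i}$. Put $G_i=\langle b_1,\dots,b_i\rangle$ and $E=G_g$. All flags in $H$ are assumed stable under $\perp$.

Over an algebraically closed field of characteristic $p>2$, let $\sZ$ be the variety of surjections $v:H\to E^{(p)}$ with Lagrangian kernel. The group $\Sp(H)$ acts on it transitively, with connected stabilizers. For a flag $E_\bullet$ in $E$, including $0$ and $E$, let $\varphi_v(E_\bullet)$ be the flag formed by the spaces $v^{-1}(E_i^{(p)})$ and their orthogonals. Define
$$M^0(v)=(0\subset H),\qquad M^{j+1}(v)=\varphi_v\bigl(M^j(v)\cap E\bigr).$$
Each flag refines the preceding one, and their limit is the canonical flag of $v$.

Let $D$ be the coordinate Lagrangian whose intersection with $E$ is spanned by the $b_{g+1-\mu_l}$. Let $v_\mu$ kill $D$ and send the other basis vectors, in order, to $b_1,\dots,b_g$. Then $M^j_\mu=M^j(v_\mu)$ and $E^j_\mu=M^j_\mu\cap E$ are coordinate flags independent of $p$, so they make sense over any field.

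\begin{definition}
We define $N(\mu)$ to be $|\mu|$ plus the number of pairs $1\leq i<i'\leq g$ such that some member of the canonical flag of $v_\mu$ contains $b_i$ but not $b_{i'}$.
\end{definition}

Let $F_j$ be the variety of flags in $H$ of the same type as $M^j_\mu$, and put $f_j=\dim F_j$. Let $Y_j$ be the variety of flags in $E$ of the same type as $E^j_\mu$. Let $O_j\subset F_j$ be the orbit of $M^j_\mu$ under the stabilizer of $E$. It consists of the flags whose members meet $E$ in the same dimensions as those of $M_\mu^j$. Put
$$e_j=d-\codim O_j .$$

For $j\geq1$, let $\Phi_j$ be the fibre of $F_j\to F_{j-1}$ through $M^j_\mu$, and $\Phi'_j$ the fibre of $Y_j\to Y_{j-1}$ through $E^j_\mu$. The flags having the same position relative to $G_\bullet$ as these base points form Schubert cells $C_j\subset\Phi_j$ and $C'_j\subset\Phi'_j$.

\begin{lemma}\label{schubert}
The following hold.
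\begin{itemize}
\item[i)] $\Phi_1$ is the Lagrangian Grassmannian, and $[\overline C_1]$ is $Q_\mu$ of the tautological quotient bundle.
\item[ii)] The identification $H/D\cong E$ given by $v_\mu$ carries $(\Phi_{j+1},C_{j+1})$ to $(\Phi'_j,C'_j)$.
\item[iii)] $C_j$ is the preimage of $C'_j$ under the map $O_j\cap\Phi_j\to\Phi'_j$, $M\mapsto M\cap E$. Both varieties are homogeneous under the stabilizer of $(E,M^{j-1}_\mu)$.
\item[iv)] $e_j=\codim C'_j$ for $j\geq1$. Hence $e_j\geq0$, $e_j=0$ for large $j$, and $N(\mu)=\sum_{j\geq0}e_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Pragacz's formula \cite{Pra}. Part (ii) holds because $v_\mu$ preserves the order of the basis vectors outside $D$.

For (iii), the numbers $\dim(M_a\cap G_b)$ with $b\leq g$ determine the others by duality. The stabilizer is transitive on $O_j\cap\Phi_j$, which is a fibre of $O_j\to O_{j-1}$. It is transitive on $\Phi'_j$ because it contains the general linear groups of the graded pieces of $E^{j-1}_\mu$.

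These facts give $\codim C_1=d=e_0$ and
$$\codim C_{j+1}=\codim C'_j=\codim C_j-(e_{j-1}-e_j),$$
so $\codim C_j'=e_j$. This codimension counts the pairs $i<i'\leq g$ such that $b_i,b_{i'}$ lie in the same graded piece of $E^{j-1}_\mu$ and $b_i$ lies in an earlier piece of $E^j_\mu$ than $b_{i'}$. Summing over $j$ proves (iv).
\end{proof}

Let $J\geq1$ be the least index with $e_J=0$. Put $\sZ_0=\sZ$, and let $\sZ_j$ be the scheme-theoretic preimage of $O_j$ under $M^j:\sZ_{j-1}\to F_j$. The sequence becomes constant, with value $\sZ_\infty$.

\begin{lemma}\label{levels}
The scheme $\sZ_j$ is smooth and irreducible of codimension $d-e_j$ in $\sZ$. In particular $\sZ_J$ is a smooth dense open subset of $\overline{\sZ}_\infty$.
\end{lemma}

\begin{proof}
For $M\in O_j$ let $M'$ be its image in $O_{j-1}$. The equation $\varphi_v(M'\cap E)=M$ forces $M=M^j(v)$, by induction on $j$. So $\sZ_j$ is isomorphic to the preimage of the diagonal of $O_j$ under
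$$\sZ\times O_j\longrightarrow F_j\times O_j,\qquad (v,M)\longmapsto(\varphi_v(M'\cap E),M).$$
Over $O_j$ this is an equivariant map of homogeneous spaces of $\Sp(H)$. It is smooth, and its fibres are orbits of parabolic subgroups, hence irreducible. The first assertion follows. For the second, $\sZ_\infty$ and $\sZ_J$ have the same dimension.
\end{proof}

Now let $\HH\supset\EE$ be the de Rham bundle of a family $X\to\sA_g$. Verschiebung is a surjection $v:\HH\to\EE^{(p)}$ with Lagrangian kernel. It is horizontal for the Gauss--Manin connection on $\HH$ and the canonical connection on $\EE^{(p)}$. A local trivialization $(\HH,\EE)\cong(H,E)$ gives a map $x\mapsto v_x$ to $\sZ$. By Oort's classification, $x$ maps to $Z_\mu$ if and only if $v_x\in\sZ_\infty$ \cite{Oo,EG}. The corresponding map from the bundle of trivializations over $\sA_g$ to $\sZ$ is smooth \cite{Zh}. Hence $\overline Z_\mu$ and $\overline{\sZ}_\infty$ have the same preimage in $X$.

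\begin{definition}
Let $X$ be smooth of dimension $d$. A point $x$ is \emph{regular} if it is a reduced isolated point of the preimage of $\sZ_J$.
\end{definition}

At a regular point $\overline Z_\mu$ is smooth, $X$ meets it transversally, and the $a$-number is exactly $a$. If $M^{J+1}_\mu=M^J_\mu$, then $\sZ_J=\sZ_\infty$ and regular points lie in $Z_\mu$ itself.

\section{Horizontal subvarieties in large characteristic}

From now on $X$ is a smooth geometrically connected quasi-projective variety of dimension $d$ over a number field $K\subset\CC$. We assume given a generically finite map $X\to\sA_g$ whose monodromy is Zariski dense in $\Sp_{2g}$.

In the proofs we may pass to a finite \'etale cover and enlarge $K$. So we may assume that $X$ has a smooth projective compactification $\overline X$, with normal crossing boundary, which maps to a smooth toroidal compactification with level structure. Then $\EE$, $\HH$ and the symplectic form extend to $\overline X$. For large $p$, the surjection $v$ extends as well, with Lagrangian kernel \cite{EG,GK}.

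We use the following convention for reduction modulo $p$. Fix a sequence of primes of $K$ with residue characteristics $p\to\infty$, and a nonprincipal ultrafilter on it. Let $k_p$ be the algebraic closures of the residue fields. Their ultraproduct is isomorphic to $\CC$ over $K$, and we fix an isomorphism. Any finite collection of complex varieties, maps and coherent sheaves is defined over a finitely generated ring, so it has a reduction to $k_p$ for almost all $p$. We denote reductions by the same letters. Conversely, a sequence of $k_p$-points of a variety defines a complex point. Statements in characteristic $p$ are meant for almost all $p$, constants do not depend on $p$, and limits are taken along the ultrafilter. A limit which is the same for all such choices is an ordinary limit.

Let $\sF\to\overline X$ be a bundle of flags in $\HH$, with fibre $F$ of dimension $f$. Over $X$ the connection defines a horizontal foliation of rank $d$ on $\sF$. Let $\sN\subset\Omega_{\sF}$ be the coherent sheaf of forms that vanish on horizontal vectors over $X$.

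\begin{lemma}\label{AS}
Let $Z\subset\sF$ be an irreducible complex subvariety dominating $X$. At a general point of $Z$, its horizontal tangent vectors form a space of dimension $\max(0,\dim Z-f)$.
\end{lemma}

\begin{proof}
We use \cite[Theorem A]{BCFN} in the following form. Let a flat principal $G$-bundle have Galois group $G$, with $G$ semisimple. Suppose an irreducible subvariety $W$ contains an irreducible horizontal analytic germ $\mathcal V$ with $\dim W<\dim\mathcal V+\dim G$. Then $\mathcal V$ projects into a subvariety over which the Galois group is smaller than $G$.

Let $r$ be the dimension in question. Clearly $r\geq\max(0,\dim Z-f)$. Suppose the inequality is strict. By the Frobenius theorem there is a horizontal germ of dimension $r$ in $Z$ through a very general point. The image $x\in X$ of this point is Hodge generic, and $X\to\sA_g$ is unramified at $x$. Apply the quoted theorem to the preimage of $Z$ in the bundle of symplectic frames, which has dimension $\dim Z-f+\dim\Sp_{2g}$. We obtain a subvariety $X'\ni x$ of positive dimension whose monodromy is not Zariski dense.

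The generic Mumford--Tate group of $X'$ is $\mathrm{GSp}_{2g}$. By \cite{An}, its connected monodromy group is normal in $\Sp_{2g}$, hence trivial. By the theorem of the fixed part, $X'\to\sA_g$ is constant. This contradicts the choice of $x$.
\end{proof}

For the rest of this section we fix the following data over $\CC$:
\begin{itemize}
\item a smooth projective variety $T$ mapping onto $\overline X$;
\item a flag bundle $\pi:P\to T$ of total dimension $n=f+e$, where $e\geq1$;
\item a morphism $\rho:P\to\sF$ over $\overline X$;
\item ample divisors $A$ on $P$ and $A_T$ on $T$.
\end{itemize}
We assume that there is a dense open $T^0\subset T$ lying over $X$ such that $\rho$ is an immersion on $P^0=\pi^{-1}(T^0)$, and that all horizontal tangent spaces of $P^0$ have dimension $e$. We write $\sN$ also for the image of $\rho^*\sN$ in $\Omega_P$, and we omit $\pi^*$. A closed subset of $P$ is \emph{vertical} if it does not map onto $T$.

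\begin{definition}
A \emph{leaf} is an integral closed subscheme $U\subset P$ over $k_p$, of dimension $e$, such that $\sN\to\Omega_U$ is zero.
\end{definition}

The degree of a leaf may grow with $p$. On $P^0$ the sheaf $\Omega_U$ is locally generated by $e$ elements, so $U\cap P^0$ is smooth with horizontal tangent spaces.

\begin{lemma}\label{density}
For each complex closed subset $Z\subsetneq P$ there is a vertical closed set containing all the leaves contained in $Z$.
\end{lemma}

\begin{proof}
We use Noetherian induction, and may assume $Z$ irreducible and not vertical. By Lemma \ref{AS}, $\Omega_Z/\sN$ has rank less than $e$ outside a proper closed subset $Z'$. For a leaf $U\subset Z$, the sheaf $\Omega_U$ is a quotient of $\Omega_Z/\sN$. So $U\subset Z'$.
\end{proof}

For an arc $y:\operatorname{Spec}k_p[[t]]\to P$, let $m(y)$ be the order along $y$ of the maximal ideal of its centre. The next lemma is an inequality of Liouville type.

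\begin{lemma}\label{liouville}
Let $Z\subset P$ be a complex closed subscheme of dimension at most $f$. There are a constant $c$ and an effective divisor $\Delta$ on $T$ such that every arc $y$ on every leaf satisfies
$$\ord_yI_Z\leq c\,\bigl(m(y)+\ord_y\Delta\bigr).$$
\end{lemma}

\begin{proof}
We use Noetherian induction. Since $I_Z$ contains a product of ideals of its reduced components, we may assume $Z$ integral. If $Z$ is vertical, take $\Delta\supset\pi(Z)$. Otherwise $\Omega_Z/\sN$ is a torsion sheaf by Lemma \ref{AS}, and its zeroth Fitting ideal defines a subscheme $Z'\subsetneq Z$. Put $u=\ord_yI_Z$ and $w=\ord_yI_{Z'}$. It suffices to prove $u\leq2w+m(y)$, and we may assume $u>2w$.

Since $w<u$, there are $n$ forms near the centre of $y$, each in $\sN$ or in $dI_Z$, whose wedge product has order $w$ along $y$. On the leaf $U$, every section of $\sN$ is an $\mathcal O_U$-linear combination of elements of $dI_U$. Expanding the wedge product, we find $h_1,\dots,h_n\in I_U\cup I_Z$ whose Jacobian determinant has order at most $w$ along $y$.

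All $h_i(y)$ vanish modulo $t^u$. By Newton's lemma there is an arc $y'\equiv y \pmod{t^{u-w}}$ in $P$ along which the $h_i$ vanish and the Jacobian does not. The common zeros of the $h_i$ with nonzero Jacobian form a finite set, so $y'$ is constant. Hence $m(y)\geq u-w$.
\end{proof}

We now apply Stepanov's method to control $m(y)$.

\begin{lemma}\label{stepanov}
Let $Z$ be as in Lemma \ref{liouville}, let $B\subset P$ be a complex closed set of dimension less than $f$, and let $\epsilon>0$. There are an effective $\QQ$-divisor $\Theta$ on $P$ and a constant $c'$ such that $\epsilon A+c'A_T-\Theta$ is nef and
$$\ord_yI_Z\leq\ord_y\Theta$$
for every arc $y$ on a leaf with centre in $B$.
\end{lemma}

\begin{proof}
Trivialize $\HH$ and choose \'etale coordinates $x_1,\dots,x_d$ at the generic point of $X$. Let $L$ be a very ample homogeneous line bundle on $F$, of degree $\delta$. The covariant derivatives $\nabla_1,\dots,\nabla_d$ act on $\CC(X)\otimes H^0(F,L^\nu)$.

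Fix an integer $R\geq1$. We look for $\Psi\neq0$ in this space such that $\nabla^\alpha\Psi$ vanishes on the nonvertical components of $B$ for all $|\alpha|<(R+\delta)\nu$. The generic fibres of these components over $X$ have dimension at most $f-1-d$. So we must solve
$$O(\nu^d\cdot\nu^{f-1-d})=O(\nu^{f-1})$$
homogeneous linear differential equations over $\CC(X)$, while the number of unknown functions grows like $\nu^f$. The ring of differential operators over $\CC(X)$ is an Ore domain. Hence for large $\nu$ the matrix of the system annihilates a nonzero column of operators. Applying this column to a suitable rational function gives $\Psi$.

The multiplicity of $\Psi$ along $\rho(P^0)$ is at most $\delta\nu$, as one sees on the generic fibre over $X$. Horizontal vectors span the normal spaces of $\rho(P^0)$. So some derivative of $\Psi$ of order at most $\delta\nu$ is nonzero on $\rho(P^0)$. Replace $\Psi$ by this derivative. Now $\rho^*\Psi\neq0$, and the vanishing conditions hold for $|\alpha|<R\nu$.

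Take $c$ and $\Delta$ from Lemma \ref{liouville}. Enlarge $\Delta$ so that it contains $T\setminus T^0$ and the images of the vertical components of $B$, and so that all the above data are regular outside it. Let $\Theta_0$ be the closure of the divisor of $\rho^*\Psi$ on $P\setminus\Delta$. Its class is $\nu L$ plus a class from $T$. Put
$$\Theta=\frac{c}{R\nu}\Theta_0+2c\Delta .$$
As $c$ does not depend on $R$, the nefness holds if $R$, and then $c'$, are large.

If the centre $b$ of $y$ lies over $\Delta$, then $m(y)\leq\ord_y\Delta$ and we are done. Otherwise the leaf is smooth at $b$. Let $\psi_\alpha$ be the function on it given by $\nabla^\alpha\Psi$ in a local trivialization of $L^\nu$. The leaf is horizontal, so each partial derivative of $\psi_\alpha$ lies in the ideal generated by the $\psi_\beta$ with $|\beta|\leq|\alpha|+1$. For $p>R\nu$, induction on $i$ gives $\psi_\alpha\in\mathfrak m_b^i$ whenever $|\alpha|+i\leq R\nu$. Thus $\ord_y\Theta_0\geq R\nu\, m(y)$, and Lemma \ref{liouville} completes the proof.
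\end{proof}

\begin{proposition}\label{excess}
For each $p$ let $U$ be a finite union of leaves and let $s>0$. Assume that
\begin{itemize}
\item[i)] $U\cdot A^e=O(s)$ and $U\cdot A^{e-1}A_T=o(s)$;
\item[ii)] the components of $U$ in any given complex vertical closed set have total degree $o(s)$.
\end{itemize}
Let $\iota:S\to P$ be a morphism from a complex projective variety of dimension $f$, and let $B\subsetneq S$ be closed. Let $\Xi$ be any union of connected components of $\iota^{-1}(U)$ contained in $B$. Then the contribution of $\Xi$ to $U\cdot\iota_*[S]$ is $o(s)$.
\end{proposition}

\begin{proof}
First let $U$ be a single leaf. Let $\Gamma\subset P\times S$ be the graph of $\iota$, and let $W$ be the normalized blow-up of $U\times S$ along $I_\Gamma$. Let $\mathcal D$ be its exceptional Cartier divisor and $\mathcal D_\Xi$ the part over $\Xi$. By \cite[Proposition 6.1]{Fu}, the contribution is
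$$\kappa=\sum_i c_i(T_P)\,(-\mathcal D)^{n-1-i}\cdot\mathcal D_\Xi .$$

Choose a very ample $A'$ on $P\times S$ such that $I_\Gamma\otimes A'$ and $T_P\otimes A'$ are globally generated. The coefficient of $\mathcal D_\Xi$ above is a fixed polynomial in the Chern classes of the globally generated bundles $A'$, $A'-\mathcal D$ and $T_P\otimes A'$. On an effective cycle, a monomial in such classes has nonnegative degree, and the degree does not decrease when each $c_i$ is replaced by $c_1^i$ \cite[Example 12.1.7]{Fu}. Therefore
$$|\kappa|\leq c_0\,\mathcal D_\Xi\cdot\Lambda^{n-1},\qquad \Lambda=2A'-\mathcal D,$$
with $c_0$ independent of $U$. Here $\Lambda$ is nef and $2A'-\Lambda$ is effective. In particular
\begin{equation}\label{trivial}
|\kappa|\leq c_0(2A')^n\cdot[U\times S]=O(U\cdot A^e).
\end{equation}

Apply Lemma \ref{stepanov} to $Z=\iota(S)$ and $\iota(B)$, and suppose $U\not\subset\Theta$. Take an arc in $W$ transversal to a component of $\mathcal D_\Xi$ at a general point, and project it to $U$. The pullback of $I_Z$ is contained in $I_\Gamma$, so the order of $\mathcal D_\Xi$ along the arc is at most that of $\Theta$. Hence $\mathcal D_\Xi\leq\Theta$ as divisors on $W$, and
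\begin{equation}\label{good}
\begin{split}
|\kappa|&\leq c_0(\epsilon A+c'A_T)(2A')^{n-1}\cdot[U\times S]\\
&\leq c''\bigl(\epsilon\,U\cdot A^e+c'\,U\cdot A^{e-1}A_T\bigr),
\end{split}
\end{equation}
where $c''$ is independent of $U$ and $\epsilon$.

Now sum over the components of $U$. Those inside $\Theta$ contribute $o(s)$ by Lemma \ref{density}, (ii) and \eqref{trivial}. The others contribute $O(\epsilon s)+o(s)$ by (i) and \eqref{good}. Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{The number of isolated points}

We write $\int_XQ_\mu$ for the integral over $X(\CC)$ of $Q_\mu$ of the Chern forms of the Hodge metric. By \cite[Corollary 5.23]{CKS}, it equals the degree of $Q_\mu$ on a compactification $\overline X$ as in Section 3.

\begin{theorem}\label{thm}
Let $X$ be a smooth geometrically connected quasi-projective variety of dimension $d=|\mu|$ over a number field. Let $X\to\sA_g$ be generically finite, with monodromy Zariski dense in $\Sp_{2g}$. Then
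\begin{itemize}
\item[i)] $\int_XQ_\mu>0$;
\item[ii)] $n_\mu(X,p)=\bigl(\int_XQ_\mu+o(1)\bigr)p^{N(\mu)}$ as the residue characteristic $p$ tends to infinity;
\item[iii)] all but $o(p^{N(\mu)})$ of these points are regular and lie outside any given proper closed subset of $X$.
\end{itemize}
\end{theorem}

We begin with positivity. The argument is of a known kind; see \cite{TT,GMST}.

\begin{proof}[Proof of Theorem \ref{thm} (i)]
In the bundle of complete flags, consider the pairs $(x,M)$ such that $\EE_x$ lies in the Schubert cell of type $\mu$ relative to $M$. They form an irreducible subvariety of codimension $d$ dominating $X$. By Lemma \ref{AS}, it has no nonzero horizontal tangent vector at a general point. This says that the period map is transversal at $x$ to a translate of the Schubert cell.

For any $x$, the Hodge metric determines a compact group acting transitively on the Lagrangian Grassmannian of $\HH_x$. Curvature changes sign on passing to the compact dual. Hence the form $Q_\mu$ at $x$ is the pullback of the invariant form representing the Schubert class. That form is the average of the currents of integration over the translates of the Schubert variety. It is nonnegative on every complex $d$-plane, and positive on one that is transversal to some translate. So the integral is positive.
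\end{proof}

We now impose the conditions $v_x\in\sZ_j$ one at a time. For later use we allow a twist. Fix a dense open $X^0\subset X_\CC$, a trivialization $(\HH,\EE)\cong(H,E)$ on it, and $\gamma\in\Sp(H)(\CC)$. Let $\sF_j$ and $\sY_j$ be the bundles over $\overline X$ of flags in $\HH$ and $\EE$, with fibres $F_j$ and $Y_j$. Consider the maps
\begin{align*}
X^0\times O_j&\longrightarrow\sF_j,&(x,M)&\longmapsto(x,\gamma^{-1}M),\\
X^0\times O_j&\longrightarrow\sY_j,&(x,M)&\longmapsto(x,M\cap E).
\end{align*}
Put $T_0=\overline X$. For $1\leq j\leq J$, choose a smooth projective compactification $T_j$ of $X^0\times O_j$ to which these maps and the projection to $T_{j-1}$ extend. Then $\dim T_j=f_j+e_j$.

Choose dense open sets $T_j^0\subset X^0\times O_j$, each mapping into the preceding one, whose horizontal tangent spaces in $\sF_j$ all have dimension $e_j$. This is possible by Lemma \ref{AS}, and there is a largest such choice. Over $k_p$, define the closed subscheme
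$$V_j^0=\{(x,M)\in T_j^0:\ v_x\gamma^{-1}\in\sZ_j,\ M=M^j(v_x\gamma^{-1})\},$$
and let $V_j$ be its closure in $T_j$. Thus $V_0=\overline X$.

For $j<J$ put $P=T_j\times_{\sF_j}\sF_{j+1}$. We have natural maps
$$\pi:P\to T_j,\qquad \rho:P\to\sF_{j+1},\qquad \iota:T_{j+1}\to P,$$
and we are in the setting of Section 3 with $f=f_{j+1}$ and $e=e_j$.

\begin{lemma}\label{section}
The scheme $V_j^0$ is empty or smooth of pure dimension $e_j$. For $j<J$, the composite $V_j\to\sY_j\xrightarrow{\varphi_v}\sF_{j+1}$ defines a section $\sigma:V_j\to P$. The components of $\sigma(V_j)$ are leaves, and $\sigma(V_j)$ meets $T^0_{j+1}$ transversally in $V^0_{j+1}$.
\end{lemma}

\begin{proof}
We use induction on $j$. The two maps from $V_j$ to $\sF_j$ agree on $V_j^0$ by definition, so they agree on $V_j$. This gives $\sigma$.

The Frobenius pullback of a subbundle is stable under the canonical connection, and $v$ is horizontal. So $\varphi_v^*\sN$ maps to zero in $\Omega_{\sY_j}$ over $X$. As $\sY_j$ is smooth, it maps to zero everywhere. It follows that the components of $\sigma(V_j)$ are leaves.

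The intersection with $T_{j+1}^0$ is $V_{j+1}^0$ by the definition of $M^{j+1}$. The tangent spaces meet in dimension $e_{j+1}$, and $T_{j+1}^0$ has codimension $e_j-e_{j+1}$ in $P$. So the intersection is transversal.
\end{proof}

Put $s_j=p^{e_0+\dots+e_{j-1}}$, so that $s_0=1$ and $s_J=p^{N(\mu)}$. Let $M_g$ be the Lagrangian member of the tautological flag on $P$. Suppose $q$ is a homogeneous polynomial in the Chern classes of the graded pieces of $\HH/M_g$. We write $q'$ for the same polynomial evaluated on the graded pieces of $\EE$ on $T_j$. The map $v$ identifies the first bundles, on $V_j$, with the Frobenius pullbacks of the second. So
\begin{equation}\label{frob}
\sigma^*q=p^{\deg q}\,q' .
\end{equation}

\begin{proposition}\label{limit}
For $0\leq j\leq J$ and $\beta\in CH^{e_j}(T_j)_\QQ$, the limit
$$\ell_j(\beta)=\lim\,(V_j\cdot\beta)/s_j$$
is finite and independent of the open sets $T_i^0$. Suppose $j<J$ and $\beta\in CH^{e_{j+1}}(T_{j+1})_\QQ$. If $\iota_*\beta$ agrees on a fibre of $\pi$ with a polynomial $q$ of degree $e_j$ as above, then $\ell_{j+1}(\beta)=\ell_j(q')$.
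\end{proposition}

\begin{proof}
The first assertion is clear for $j=0$. Assume it for some $j<J$, and put $U=\sigma(V_j)$ and $e=e_j$. The Chern classes of the graded pieces generate $CH^*(P)_\QQ$ over $CH^*(T_j)_\QQ$. So $q$ exists, and $\iota_*\beta-q$ lies in the ideal generated by $CH^{>0}(T_j)$. By \eqref{frob},
\begin{equation}\label{virtual}
U\cdot\iota_*\beta=p^e\,V_j\cdot q'+O(p^{e-1}s_j)=\bigl(\ell_j(q')+o(1)\bigr)s_{j+1}.
\end{equation}

We check the hypotheses of Proposition \ref{excess} with $s=s_{j+1}$. By \eqref{frob}, $cpA_T-\sigma^*A$ is ample on $V_j$ for some constant $c$. This gives (i). If $\Delta\subsetneq T_j$ is closed, replacing $T_j^0$ by $T_j^0\setminus\Delta$ removes exactly the components of $V_j$ inside $\Delta$. It does not change $\ell_j(A_T^e)$, so these components have total degree $o(s_j)$. This gives (ii).

By linearity we may assume that $\beta$ is a product of Chern classes of globally generated bundles. For each $p$, represent it by the degeneracy locus $S$ of general sections over $k_p$. By Kleiman's theorem on general translates, $S$ has pure dimension $f_{j+1}$ or is empty, and it has no component outside $T^0_{j+1}$. Also $S$ meets $V_{j+1}$ in finitely many points, all in $T_{j+1}^0$. The chosen sections define complex sections, so $S$ is the reduction of one complex scheme.

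By Lemma \ref{section}, $\iota^{-1}(U)\cap S$ is the disjoint union of the finite set $V_{j+1}\cap S$ and a closed set $\Xi\subset S\setminus T^0_{j+1}$. By transversality, the finite set contributes $V_{j+1}\cdot\beta$ to $U\cdot\iota_*\beta$. Proposition \ref{excess}, applied to each component of $S$, shows that $\Xi$ contributes $o(s_{j+1})$. With \eqref{virtual}, this gives $\ell_{j+1}(\beta)=\ell_j(q')$ for every choice of the open sets, and completes the induction.
\end{proof}

\begin{corollary}\label{count}
For every choice of $X^0$, $\gamma$ and the $T_j^0$,
$$\#V_J=\Bigl(\int_XQ_\mu+o(1)\Bigr)p^{N(\mu)} .$$
\end{corollary}

\begin{proof}
Put $\beta_0=Q_\mu$. For $1\leq j\leq J$, let $\beta_j$ be a polynomial of degree $e_j$ in the Chern classes of the graded pieces of $\EE$ which restricts to $[\overline{C'_j}]$ on $\Phi'_j$. Then $\beta_J=1$.

Translating by the stabilizer of $E$, we identify a general fibre of $P\to T_j$ with $\Phi_{j+1}$. The corresponding fibre of $T_{j+1}$ is a compactification of $O_{j+1}\cap\Phi_{j+1}$ mapping to $\Phi'_{j+1}$. Take a general translate of $\overline{C'_{j+1}}$ under the group in Lemma \ref{schubert}(iii). Its preimage has no component in the boundary and is generically reduced. So $\iota_*\beta_{j+1}$ restricts to $[\overline C_{j+1}]$ on the fibre.

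By Lemma \ref{schubert}(i), (ii) and Proposition \ref{limit}, we get $\ell_{j+1}(\beta_{j+1})=\ell_j(\beta_j)$. Hence $\ell_J(1)=\ell_0(Q_\mu)=\int_XQ_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm} (ii), (iii)]
For $\gamma=1$, the scheme $V_J$ is reduced and is open in the preimage of $\sZ_J$. So its points are regular. By Corollary \ref{count}, every dense open subset of $X$ contains at least $(\int_XQ_\mu+o(1))p^{N(\mu)}$ regular points.

For the upper bound, consider over $k_p$
$$I=\{(x,\gamma)\in X^0\times\Sp(H):\ v_x\gamma^{-1}\in\overline{\sZ}_\infty\}.$$
The group acts transitively on $\sZ$ with connected stabilizers. So Lemma \ref{levels} shows that $I$ is irreducible of dimension $\dim\Sp(H)$. Let $I^0\subset I$ consist of the pairs for which $x$ comes from $V_J$, formed with this $\gamma$ and the largest open sets $T_j^0$. It is open, being defined by rank conditions, and it has points over $\gamma=1$. Hence $I\to\Sp(H)$ is dominant and generically finite, and its general fibre lies in $I^0$.

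The group $\Sp(H)$ is normal. By Zariski's main theorem, the number of isolated points in the fibre over $1$ is at most the number of points in a general fibre. Choose a general $\gamma$ for each $p$. These define a complex $\gamma$, and Corollary \ref{count} counts the general fibre. We conclude that $X^0$ contains at most $(\int_XQ_\mu+o(1))p^{N(\mu)}$ isolated points.

Finally cover $X$ by finitely many such $X^0$. Let $X^1$ be their intersection with the given closed subset removed. The regular points of $X^1$ already attain the upper bound in each $X^0$. So there are only $o(p^{N(\mu)})$ other isolated points.
\end{proof}

\section{Curves with given $p$-torsion}

\begin{corollary}\label{curves}
Let $g\geq3$ and $|\mu|=3g-3$. Then $\int_{\overline{\sM}_g}Q_\mu>0$, and the number of isomorphism classes of smooth curves that are isolated in the preimage of $\overline Z_\mu$ satisfies \eqref{main}. All but $o(p^{N(\mu)})$ of them are regular points and have no nontrivial automorphism.
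\end{corollary}

\begin{proof}
Apply Theorem \ref{thm} to the moduli space of curves with symplectic level $3$ structure. The Torelli map is quasi-finite, and the monodromy has finite index in $\Sp_{2g}(\mathbb Z)$. The curves with automorphisms form a proper closed subset. Now divide by the degree of the cover.
\end{proof}

The constant and the exponent have closed forms for $\mu=(g,g-1,g-2)$, a type of $p$-rank $0$ and $a$-number $3$. Below $B_{2g}$ denotes a Bernoulli number.

\begin{corollary}\label{bernoulli}
Let $g\geq3$. The number of smooth curves of genus $g$ over $\overline{\mathbb F}_p$ which have Ekedahl--Oort type exactly $(g,g-1,g-2)$, and are isolated among such curves, is asymptotic to
$$\frac{1}{2\,(2g-2)!}\,\frac{|B_{2g-2}|}{2g-2}\,\frac{|B_{2g}|}{2g}\;p^{N},$$
where
$$N=3g-3+\binom g2-\begin{cases}g&\text{if }3\mid g,\\ \lfloor (g+1)/3\rfloor&\text{otherwise.}\end{cases}$$
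\end{corollary}

\begin{proof}
Since $\lambda_g^2=0$, we have $Q_\mu=\lambda_g\lambda_{g-1}\lambda_{g-2}=\frac12\lambda_{g-1}^3$. Its integral is computed in \cite{FP}.

Here $D=G_3+\langle b_{g+1},\dots,b_{2g-3}\rangle$. For $i\leq g-3$, the space $v_\mu^{-1}(G_i)$ and its orthogonal meet $E$ in $G_{i+3}$ and $G_3$. For $g-3<i\leq g$, they meet $E$ in $E$ and $G_{g-i}$. So the canonical flag cuts out on $E$ the spaces $G_i$ with $i\equiv0$ or $g\pmod 3$. This gives $N$.

Each $E^j_\mu$ consists of spaces $G_i$, so each cell $C'_j$ is a point. Thus $e_J=0$ forces $\Phi'_J$ to be a point, and $M^{J+1}_\mu=M^J_\mu$. Hence regular points have type exactly $\mu$. As $Z_\mu$ is open in $\overline Z_\mu$, Corollary \ref{curves} applies.
\end{proof}

For $g=3,4,5,6$ the main terms are
$$\frac{p^6}{1451520},\qquad \frac{p^{14}}{87091200},\qquad \frac{p^{20}}{2554675200},\qquad \frac{691\,p^{24}}{31384184832000}.$$
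The first agrees with the known number of superspecial curves of genus $3$ \cite{Br}. For $g\leq6$ this stratum is supersingular \cite[Theorem 4.8]{CO}. Supersingular curves of genus $5$ were constructed in \cite{BP} for $p\equiv3\pmod4$, and Ray has proved that they exist in genus $5$ and $6$ for all $p$ (see the account in \cite{SS}). For large $p$, Corollary \ref{bernoulli} supplies at least a constant times $p^{20}$, respectively $p^{24}$, such curves without automorphisms, lying outside any given hypersurface.

The case $\mu=(d)$ gives an asymptotic answer, for dense monodromy, to the problem on lower $p$-ranks raised at the end of the introduction of \cite{CP}.

\begin{corollary}
Let $X$ be as in Theorem \ref{thm}, with $d\leq g$. The number of isolated points of its locus of $p$-rank at most $g-d$ is asymptotic to $p^{d(d+1)/2}\int_X\lambda_d$. Almost all of them are transversal and have $a$-number $1$.
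\end{corollary}

\begin{proof}
For $\mu=(d)$, the canonical flag cuts out on $E$ the spaces $0$, $E$ and $\langle b_{g-d+1},\dots,b_{g-d+i}\rangle$ for $1\leq i\leq d$. So $N(\mu)=d+\binom d2$.
\end{proof}

\section{A conjectural refinement}

Theorem \ref{thm} counts points of the closed stratum $\overline Z_\mu$. It determines the exact type of almost all of them when the canonical flag is complete after $J$ steps, as in Corollary \ref{bernoulli}. In the remaining cases, membership in $Z_\mu$ imposes further open conditions on the finite set $V_J$. The estimates of Section 3 need leaves of positive dimension, so they say nothing about these conditions.

\begin{conjecture}
In Theorem \ref{thm}, all but $o(p^{N(\mu)})$ of the isolated points lie in the open stratum $Z_\mu$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

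\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{BP} J. Booher and R. Pries, \emph{Producing supersingular curves of genus five}, arXiv:2410.20262.

\bibitem{Br} B. Brock, \emph{Superspecial curves of genera two and three}, Thesis, Princeton University, 1993.

\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

\bibitem{CP} R. Cavalieri and R. Pries, \emph{Mass formula for non-ordinary curves in one dimensional families}, arXiv:2308.14891.

\bibitem{CO} C.-L. Chai and F. Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. \textbf{173} (2011).

\bibitem{EG} T. Ekedahl and G. van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, arXiv:math/0412272.

\bibitem{FP} C. Faber and R. Pandharipande, \emph{Hodge integrals and Gromov--Witten theory}, Invent. Math. \textbf{139} (2000).

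\bibitem{Fu} W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{GW} A. Ghosh and K. Ward, \emph{The number of roots of polynomials of large degree in a prime field}, arXiv:1210.1893.

\bibitem{GK} W. Goldring and J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, preprint, 2024.

\bibitem{HB} D. R. Heath-Brown, \emph{An estimate for Heilbronn's exponential sum}, in: Analytic Number Theory, Vol. 2, Birkh\"auser, 1996.

\bibitem{Hr} E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem{IKO} T. Ibukiyama, T. Katsura and F. Oort, \emph{Supersingular curves of genus two and class numbers}, Compositio Math. \textbf{57} (1986).

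\bibitem{MW} B. Moonen and T. Wedhorn, \emph{Discrete invariants of varieties in positive characteristic}, Int. Math. Res. Not. (2004).

\bibitem{Oo} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of Abelian Varieties, Progr. Math. \textbf{195}, Birkh\"auser, 2001.

\bibitem{Pra} P. Pragacz, \emph{Algebro-geometric applications of Schur $S$- and $Q$-polynomials}, in: Lecture Notes in Math. \textbf{1478}, Springer, 1991.

\bibitem{Pri} R. Pries, \emph{The Torelli locus and Newton polygons}, arXiv:2509.00998.

\bibitem{TT} S. Tayou and N. Tholozan, \emph{Equidistribution of Hodge loci II}, Compositio Math. \textbf{159} (2023).

\bibitem{WZ} T. Wedhorn and P. Ziegler, \emph{Tautological rings of Shimura varieties and cycle classes of Ekedahl--Oort strata}, arXiv:1811.04843.

\bibitem{Zh} C. Zhang, \emph{Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type}, Canad. J. Math. \textbf{70} (2018).

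\bibitem{SS} \emph{The existence of supersingular curves of genus five with a prescribed elliptic quotient in every odd characteristic}, arXiv:2612.46734.

\end{thebibliography}

\end{document}
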